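# The Quantum Query Complexity of Boolean Matrix Product Verification

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many entries must a quantum algorithm query to check the Boolean product of two $n\times n$ matrices? We prove a lower bound of $n^{17/12-o(1)}$. It improves the $\Omega(n^{5/4})$ bound of Gilani, Le Gall and Zhou and matches the exponent of their algorithm. First, we build random instances on Ruzsa–Szemerédi graphs at a range of densities. Second, we hide the claimed product behind linear masks that have a stable decoder. Third, we map valid instances to invalid ones by an operator that nearly commutes with every query. The same exponent follows for Orthogonal Vectors in linear dimension and for deciding whether a graph has diameter at most two.

## 1 Introduction

An entry of a Boolean product is one when it has a *witness*, a coordinate where both vectors are one. Boolean matrix product verification, $\mathrm{BMPV}_n$, asks whether $AB=C$ for given $A,B,C\in\{0,1\}^{n\times n}$. Write $Q$ for bounded-error quantum query complexity. Nested Grover search gives $Q(\mathrm{BMPV}_n)=O(n^{3/2})$ [BS06]. Gilani, Le Gall and Zhou [GLZ26] proved the bounds $\Omega(n^{5/4})$ and $\widetilde O(n^{17/12})$, and left the gap as their main open problem.

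A simple instance shows the difficulty. Draw $A$ and $B$ with density $n^{-1/2}$, and change one zero of $C=AB$ to one. Inserting a witness in any of $n$ coordinates repairs this error. If the $n^2$ possible errors had unrelated repairs, verification would cost $n^{3/2}$. But the two inserted ones also become witnesses for about $\sqrt n$ other entries. A repair therefore disturbs $C$, and a single query can detect repairs for many entries.

**Hiding the product.** We add a parity of hidden bits to each entry of $C$. The hidden bits occur at many scales, so that unmasking $R$ entries of a row costs about as much as finding $R$ of its ones (Section 2).

**Separating the repairs.** We flag the entries on which the algorithm has made progress. A repair avoids every coordinate that could serve another flagged entry in its row or column. The flags change slowly enough that this rule costs no more than the repair itself (Section 3).

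**Theorem 1 (Product verification).** $Q(\mathrm{BMPV}_n)\ge n^{17/12-o(1)}$, even when $C$ is the all-ones matrix. With the upper bound of [GLZ26], this gives $Q(\mathrm{BMPV}_n)=n^{17/12\pm o(1)}$.

Let $\mathrm{OV}_n$ ask whether two of $n$ vectors in $\{0,1\}^n$ have disjoint supports. Let $\mathrm{DIAM}_n$ ask whether an $n$-vertex graph, given by its adjacency matrix, has diameter at most two.

**Corollary 2.** Both $Q(\mathrm{OV}_n)$ and $Q(\mathrm{DIAM}_n)$ equal $n^{17/12\pm o(1)}$.

This follows by padding from the reductions in [GLZ26]:
$$Q(\mathrm{OV}_n)\le Q(\mathrm{BMPV}_n)=O(n^{5/4}+Q(\mathrm{OV}_{2n+2})),\qquad Q(\mathrm{DIAM}_n)\le Q(\mathrm{OV}_n)\le Q(\mathrm{DIAM}_{2n}).$$
All three problems are thus polynomially harder than triangle detection, which takes $\widetilde O(n^{5/4})$ queries [LG14].

| Work | Lower bound | Upper bound |
|---|---|---|
| [BS06] | $\Omega(n)$ | $O(n^{3/2})$ |
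| [CKK12] | $\widetilde\Omega(n^{19/18})$ | |
| [GLZ26] | $\Omega(n^{5/4})$ | $\widetilde O(n^{17/12})$ |
| This work | $n^{17/12-o(1)}$ | |

*Table 1. Quantum query bounds for $\mathrm{BMPV}_n$.*

Section 4 derives the theorem from a bound on one query. Appendix A proves that bound.

## 2 The hard instances

Fix $\delta\le1/60$ with $1/(6\delta)$ an integer. Let $n$ be the $(1/\delta)$-th power of a large odd integer, and put
$$g=n^{1/6},\qquad N=n^{5/6},\qquad \eta=n^{-\delta},\qquad t=2400/\delta .$$
A *scale* is a multiple of $\delta$ in $[1/3,1]$. A *level* is a scale in $[1/3,5/6]$. Write
$$R_s=n^s,\qquad \tau_s=\eta^3R_s,\qquad s^*=7/6-s.$$
Constants may depend on $\delta$. The symbol $\lesssim$ also hides powers of $\log n$. We transpose $B$, so there are $n$ $A$-rows and $n$ $B$-rows.

**Channels.** By [Beh46], some $S\subseteq\mathbb Z_g$ of size $g^{1-o(1)}$ has no solution of $x+y=2z$ except $x=y=z$. For each level $s$ we create $t$ *channels*. A channel has $g$ blocks of columns indexed by $\mathbb Z_g$. A block consists of $t$ *layers* of $N$ columns.

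Every row has a label in $\mathbb Z_g$ in each channel. An $A$-row with label $a$ has independent Bernoulli$(p)$ bits in the blocks $a+S$. A $B$-row with label $b$ has independent Bernoulli$(p')$ bits in the blocks $b-S$. Other entries are zero. Here $p=R_s/n$ and $p'=R_{s^*}/n$, so
$$pp'=1/N,\qquad R_sp'=g,\qquad p,p'\le1/g. \tag{1}$$
The channel has scale $s$ for $A$-rows and scale $s^*$ for $B$-rows. A *part* of a row is one of its random blocks.

Let $E$ consist of the pairs $(i,j)$ whose labels satisfy $b-a\in\{2z:z\in S\}$ in every channel. Such a pair has exactly one common random block per channel. We say that $j$ *uses* this part of row $i$ and is a *partner* of that part. Let $T_{ij}$ indicate that the pair has no witness in any channel. Then $\Pr[T_{ij}=1]=\Omega(1)$.

We fix labels with the following properties.

- **(L1)** $|E|=n^{2-o(1)}$.
- **(L2)** Two distinct rows on the same side have equal labels in at most 20 channels.
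- **(L3)** Given at most $g\eta$ parts of one row, at most $g$ opposite rows use $t/8$ or more of them.

Uniform random labels satisfy (L1) with probability $n^{-o(1)}$, since $\mathbb E|E|=n^{2-o(1)}$. They violate (L2) with probability $O(n^2g^{-21})$. For (L3), fix at most $g\eta$ channel–label pairs. A row matches $t/8$ of them with probability $O(\eta^{t/8})\le n^{-3}$, so $g$ rows do so with probability at most $n^{-2g}$. There are $2^{O(g)}$ choices to consider. Hence suitable labels exist.

**Masks.** Each row also has $R_s$ *cells* at every scale $s$. A cell has a value $v\in\{0,1\}$ and a location $u\in[n/R_s]$. It is stored as $2n/R_s$ bits with a single one at $(v,u)$.

An index $j\in[n]$ selects a set $\Gamma_s(j)$ of cells. Put $\Gamma_1(j)=\{j\}$. For $s<1$ choose sets of size $t$ such that
$$\Big|\bigcup_{j\in Z}\Gamma_s(j)\Big|\ge0.9\,t|Z|\qquad\text{whenever }|Z|\le2\sqrt\eta R_s. \tag{2}$$
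Random sets work, since a fixed $Z$ of size $z$ fails with probability at most $2^{tz}(2tz/R_s)^{tz/10}\le n^{-100z}$.

The mask $\mu_{ij}$ is the parity of the values that $j$ selects in $A$-row $i$ and that $i$ selects in $B$-row $j$, over all scales. An input consists of the channel bits, the cell bits, and a *masked bit* $c_{ij}$ for each pair in $E$. It is *positive* if some $(i,j)\in E$ has $T_{ij}=1$ and $c_{ij}\oplus\mu_{ij}=1$.

**Lemma 3 (Reduction).** There are two square Boolean matrices of order $O(n)$ whose product has a zero entry exactly when the input is positive. Each of their entries depends on at most one input bit.

*Proof.* A mask reads a constant number of cells, which we call slots. Make one copy of each row for every guess $\gamma$ of all slot values. Give the copies $(i,\gamma)$ and $(j,\gamma')$ four groups of coordinates.

1. The first group holds the channel bits.
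2. The second holds the unit vector at $\gamma$ and the complement of the unit vector at $\gamma'$.
3. In the third, $(j,\gamma')$ holds the unit vector at $j$. The copy $(i,\gamma)$ has a zero at $j$ exactly when $(i,j)\in E$ and $c_{ij}\oplus\operatorname{parity}(\gamma)=1$.
4. Each slot in row $i$ gets $n$ coordinates, divided among the cells of its scale. For each cell, $(i,\gamma)$ writes the bits belonging to the value opposite to its guess. The copy $(j,\gamma')$ writes ones on the cell selected by $j$. Slots in row $j$ are symmetric.

Two copies are disjoint exactly when both guesses are correct and $(i,j)$ makes the input positive. Repeat rows and add zero columns to obtain square matrices. ∎

A *null input* has random channel bits, independent uniform cells, and $c_{ij}=(1-T_{ij})\oplus\mu_{ij}$. It is never positive. When $T_{ij}=1$, flipping $c_{ij}$ gives a positive input, which we call *planted at $(i,j)$*.

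### 2.1 Why the exponent is 17/12

This subsection is motivation and is not used in the proof.

**Checking pairs.** Checking one pair by search costs $\sqrt N$. Searching all of $E$ then costs about $n\sqrt N=n^{17/12}$. We must show that a query makes total squared progress about $1/N$ over all pairs.

**Learning rows.** Learning a row at scale $s$ costs about $\sqrt{nR_s}$. Say that a row has level $l$ if its scales from $l$ upward are mostly unknown. A pair with levels $l,l'$ has a channel unknown on both sides while $l+l'\le7/6$.

With $q$ queries, an algorithm can hold about $q/\sqrt{nR_{m^*}}$ rows at level $m^*$. One query moves an opposite row past level $m$ with amplitude $1/\sqrt{nR_m}$. At $q=n^{17/12}$ the total squared progress is
$$\frac{q}{\sqrt{nR_{m^*}}}\cdot\frac1{nR_m}=n^{-2/3-m/2}\le\frac1N\qquad(m\ge1/3).$$
At $m=5/6$ all $n$ opposite rows count, and $n/(nR_m)$ is again $1/N$.

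## 3 Row loads and repair operators

**The state space.** We regard the algorithm's state as a function $\varphi$ from null inputs to its workspace, with the $L^2$ norm. A query applies the phase $(-1)^{\text{bit}}$. Put $\varepsilon_{ij}=2T_{ij}-1$, so that a query to $c_{ij}$ applies $\varepsilon_{ij}(-1)^{\mu_{ij}}$.

For a channel bit $k$ of an $A$-row, let $A_k$ multiply by that bit, and let $F_k=I-\mathbb E_k$. The bit is *recorded* when $F_k=1$. On this bit, $A_k$ and $F_k$ are rank-one projectors with squared overlap $1-p$. Hence
$$\tfrac13(F_k+p)\preceq A_k+p\preceq3(F_k+p). \tag{3}$$
We give definitions for $A$-rows. Primes denote the symmetric objects for $B$-rows.

### 3.1 Decoding and flagging

The Fourier basis for the cell values of a row is indexed by a binary vector $\sigma$, its *syndrome*. A query to $c_{ij}$ adds the cells selected by $j$ to the syndrome of row $i$.

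**Lemma 4 (Stable decoder).** There is a random map from syndromes to a string $P\in\{0,1,*\}^n$ and integer loads $0\le\ell_s\le n$ with these properties.

- (a) The zero syndrome gives $P=0$ and zero loads.
- (b) Adding all cells selected by $j$ exchanges $0$ and $1$ in $P(j)$ and changes nothing else. A star stays a star.
- (c) Flipping one syndrome bit changes $O(1)$ coordinates of $P$, and changes the loads by $O(1)$, in expectation.
- (d) Let $m<r$ be scales, and suppose $\ell_s\le2\tau_s$ for all $s\ge m$. A flip at scale $r$ changes nothing except $\ell_r$ and $\ell_{r-\delta}$.

Use independent decoders for the rows, and fix row $i$. A partner $j$ is *open* if $P(j)=*$. An open partner *freezes* the columns where it has ones, in the parts it uses. Let $D_\pi$ be the set of recorded, unfrozen columns in part $\pi$. Functions of these sets act trivially on frozen bits. They are diagonal in the syndrome and in the bits of the $B$-rows.

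Join each partner of $\pi$ to the columns of $\pi$ where it has ones. Call this graph *sparse* if every set of $x\le\sqrt\eta/p'$ vertices spans at most $tx/4$ edges.

**Lemma 5 (Stable flags).** For a sparse graph there are weights $h_j(D)\in[0,1]$, indexed by partners $j$ and column sets $D$, with these properties.

- (a) $h_j(D)=1$ if $p'|D|\le2\eta$ and $j$ has at least $t$ neighbors in $D$.
- (b) $\sum_jh_j(D)\le2\min(|D|,1/p')$.
- (c) Adding one column to $D$ changes the weights by $O(1)$ in $\ell_1$.

If the graph is not sparse, put $h=0$.

Let $\chi(x)=\min(1,\max(0,2-x))$, and let $o$ be the number of stars in $P$. For a level $m$ define
$$\Lambda_m=\prod_{s\ge m}\chi\left(\frac{\ell_s+o+\sum_{\pi\text{ of scale }s}\min(|D_\pi|,1/p')}{\tau_s}\right),\qquad\Lambda_{1/3-\delta}=0.$$
Let $V_i$ be the product of $\varepsilon_{ij}$ over $(i,j)\in E$ with $P(j)=1$. The *row weight* is $L_{i,m}=V_i\Lambda_mV_i$. Conjugation by $V_i$ removes the phases that the decoder attributes to masked-bit queries.

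### 3.2 The repair operator

Fix $(i,j)\in E$. Define $\lambda_m$ like $\Lambda_m$, but omit the parts used by $j$ from the sum. Put $w_m=\lambda_m-\lambda_{m-\delta}$.

**Allowed columns.** Consider a channel $c$ of scale $s$ and the part $\pi$ used by $j$. For every other partner $u$ of $\pi$, and every $k\in\pi$, put
$$f^{j}_u=\mathbf 1[u\text{ is open}]+\sum_{\substack{\rho\text{ of scale }s\\ \text{used by }u,\text{ not by }j}}h_u(D_\rho),\qquad d_k=\max\Big\{0,\ 1-\sum_{u\ne j}f^j_u\,(B_u[k]+p')\Big\}.$$
In particular, $d_k=0$ on columns frozen by partners other than $j$.

We call $\lambda_m,d_k,\lambda'_m,d'_k$ the *controls*. They commute with each other and act trivially on the common blocks of rows $i$ and $j$. We can therefore treat them as scalars when defining operators on those blocks.

**Inserting witnesses.** In one layer, let $T$ indicate that the pair has no witness. Let $x^k$ be $x$ with both rows set to one in column $k$. Define
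$$(M\varphi)(x)=T(x)\,\frac1N\sum_kd_kd'_k\,\varphi(x^k).$$
Let $T_c$ and $\Theta_c$ be the tensor products of $T$ and of $T-M$ over the layers of channel $c$. For a level $l$, let $\Theta^{(l)}$ apply $\Theta_c$ in the channels of $A$-scale $l$ and $T_c$ in all others.

**Example.** Take just two layers, with all columns allowed. On inputs without a witness, $T-\Theta$ acts as $M_1+M_2-M_1M_2$. Every term evaluates the state on a repaired input. Yet the sum returns the original value whenever the state ignores at least one layer.

**Cutoffs.** In channel $c$ put
$$\beta=\frac1N\sum_{k\in\pi}(1-d_k),\qquad\nu=\chi\Big(\frac{\beta+p'\sum_kF_k}{\eta}\Big).$$
The last sum runs over columns of $\pi$ not frozen by a partner other than $j$. Write $\nu_0=\nu$ and $\nu_1=1-\nu$. For $x,y\in\{0,1\}$ set
$$X^c_{xy}=T_c\,\nu_x\nu'_y\,T_c+(1-T_c)\,\nu_x\nu'_y\,(1-T_c).$$
A pattern $(x_c,y_c)_c$ is *$(l,l')$-admissible* if each $A$-scale $s\ge l$ has at most $t/4$ channels with $x_c=1$, and each $B$-scale $s\ge l'$ has at most $t/4$ channels with $y_c=1$. Let $Z_{l,l'}$ be the sum of $\bigotimes_cX^c_{x_cy_c}$ over these patterns.

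Let $V$ be the product of all factors of $V_i$ and $V'_j$ other than $\varepsilon_{ij}$. Summing over levels, define
$$U_{ij}=V\Big(\sum_{l+l'\le7/6}w_l\,w'_{l'}\,(T_{ij}-\Theta^{(l)})\,Z_{l,l'}\Big)V. \tag{4}$$
We have $MT=0$, and $Z_{l,l'}$ commutes with $T_{ij}$. So each summand vanishes when multiplied on the right by $T_{ij}$.

**Cell locations.** For a cell with value $v$, let $J$ project onto constant functions of its location. Apply the isometry $\varphi\mapsto J\varphi\otimes|\bot\rangle+(1-J)\varphi\otimes|v\rangle$ to every cell, and call the product $\mathcal J$. Put
$$\widehat U_{ij}=\mathcal J^\dagger(\mathbb E\,U_{ij})\mathcal J,$$
where the expectation is over the decoders. Define $\widehat L_{i,m}$ in the same way.

Let $O$ be the query operator on null inputs. Let $O^{ij}$ be $O$ with the sign of the query to $c_{ij}$ reversed.

**Proposition 6 (One query).** Let $\psi_0,\dots,\psi_q$ be the states of an algorithm on null inputs, with $q\le n^{17/12}$. Uniformly over pairs, $\|\widehat U_{ij}\|=O(1)$ and $\|\widehat U_{ij}\psi_0-T_{ij}\psi_0\|=o(1)$. For every $a<q$,
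$$\sum_{(i,j)\in E}\big\|(O^{ij}\widehat U_{ij}-\widehat U_{ij}O)\psi_a\big\|^2\lesssim\frac{n^{11\delta}}N.$$

## 4 The lower bound

*Proof of Theorem 1.* Suppose an algorithm recognizes positive inputs with $q\le n^{17/12}$ queries and a sufficiently small constant error $\gamma$. Let $\psi^{ij}_a$ be its state on inputs planted at $(i,j)$, extended by zero where $T_{ij}=0$. This state starts at $T_{ij}\psi_0$ and evolves under $O^{ij}$. Put
$$W_a=\Big(\sum_{(i,j)\in E}\|\psi^{ij}_a-\widehat U_{ij}\psi_a\|^2\Big)^{1/2}.$$
Proposition 6 gives $W_0=o(\sqrt{|E|})$. Workspace operators commute with $\widehat U_{ij}$, so it also gives $W_{a+1}-W_a\lesssim n^{5.5\delta}/\sqrt N$.

The accepting component of $\psi^{ij}_q$ has norm at least $\sqrt{1-\gamma}\,\|T_{ij}\psi_0\|=\Omega(1)$. That of $\widehat U_{ij}\psi_q$ has norm $O(\sqrt\gamma)$. Hence $W_q=\Omega(\sqrt{|E|})$. By (L1), for large $n$,
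$$q\ge n^{17/12-6\delta}.$$
Error reduction costs a constant factor. Lemma 3 transfers the bound to matrices of order $O(n)$ with all-ones target. Padding covers all large orders, and $\delta$ is arbitrarily small. ∎

## 5 Related work

**Product verification.** Childs, Kimmel and Kothari [CKK12] obtain a superlinear bound by composing a depth-two formula with search gadgets. Our cells are gadgets of that kind. The lower bound of [GLZ26] embeds copies of the surjectivity problem of Beame and Machmouchi [BM12]. It already exploits the freedom to put a missing witness in any column. Its witnesses serve single pairs, whereas each one in our channels serves polynomially many. Our extreme levels $1/3$ and $5/6$ are the two parameter exponents of the algorithm in [GLZ26].

**Recording and planting.** The use of Fourier support as a record comes from Zhandry [Zha19], and for biased bits from Hamoudi and Magniez [HM23]. Belovs [Bel26] studies transfer operators between input distributions. Gilani and Zhou [GZ26] combine planting with Ruzsa–Szemerédi-type graphs to bound the search for constant-size all-ones certificates. Our certificates assert the absence of witnesses and have polynomial size. Smooth degree cutoffs appear in Belovs and Rosmanis [BR14]. The isometry $\mathcal J$ is a form of adversary composition [HLŠ07], and Section 4 is a hybrid argument [BBBV97].

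**Combinatorial tools.** The channel layout is the Ruzsa–Szemerédi construction [RS78]. The masks are expander codes [SS96]. Our closure is the predimension closure of Hrushovski [Hru93]. Related closures on expanders are used in proof complexity [AR01].

## 6 Limitations

**Subpolynomial factors.** The theorem determines the exponent. Behrend's construction and the spacing of the scales each lose more than a polylogarithmic factor. We do not know whether $\widetilde\Omega(n^{17/12})$ holds.

**Other parameters and models.** The bound concerns square matrices and queries to single entries. It does not determine the complexity of Orthogonal Vectors in other dimensions, and it gives no bound on approximate degree.

## A Complete proofs

**Reading order.** Sections A.1 and A.2 prove the flag and decoder lemmas, which are purely combinatorial. Section A.3 removes atypical states. Section A.4 treats one channel, and Section A.5 sums over the pairs in one row. Section A.6 passes to actual queries and proves Proposition 6.

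### A.1 Closures and flags

Let $e(X)$ count the edges of a hypergraph contained in a vertex set $X$. Put $\partial(X)=|X|-\alpha e(X)$, with $\alpha$ uniform in a fixed positive interval $I$. Assume that $\partial(X)\ge\kappa|X|$ whenever $|X|\le\rho$ and $\alpha\in I$, for a constant $\kappa>0$. Below, *small* means of size $O(\sqrt\eta\rho)$.

For small $D$, minimize $\partial$ over supersets of size at most $\rho$. Every minimizer has size at most $|D|/\kappa$. Since $\partial$ is submodular, there is a largest minimizer $\operatorname{cl}(D)$, and it is monotone in $D$.

Call $X$ *closed* if $X=\operatorname{cl}(X)$. Equivalently, every proper superset of size at most $\rho$ has larger $\partial$. Closures are closed. By monotonicity, so is the intersection of two small closed sets.

Suppose $K$ and $K^+$ minimize $\partial$ over two families that do not depend on $\alpha$, and that $0\le\partial(K^+)-\partial(K)\le1$ throughout $I$. The two minima have derivatives $-e(K)$ and $-e(K^+)$ almost everywhere. Integration gives
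$$\mathbb E_\alpha[e(K^+)-e(K)]\le1/|I|. \tag{5}$$
This applies to $K=\operatorname{cl}(D)$ and $K^+=\operatorname{cl}(D\cup\{k\})$. In that case $|K^+\setminus K|\le1+\alpha(e(K^+)-e(K))$ has expectation $O(1)$.

*Proof of Lemma 5.* Take $\rho=\sqrt\eta/p'$ and $I=[1/t,2/t]$. Sparsity gives $\kappa=1/2$. Put
$$h_j(D)=\chi\big(p'|D|/(2\eta)\big)\cdot\Pr_\alpha[j\in\operatorname{cl}(D)],$$
with value zero when the first factor vanishes. Adding a partner with $t$ neighbors in $D$ cannot increase $\partial$, which gives (a). The size bound on closures gives (b). For (c), the probabilities change by $O(1)$ in total. The first factor changes by at most $p'/(2\eta)$, and only when the probabilities sum to $O(\eta/p')$. ∎

### A.2 Proof of Lemma 4

At scale $1$, output the syndrome itself and put $\ell_1=0$. Process the other scales in decreasing order. The stage at scale $s$ receives the preceding output $P^0$ and the syndrome $\sigma$ at its own scale. The last output is $P$.

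Let $G$ be the binary matrix with columns $\Gamma_s(j)$, and put $\rho=\sqrt\eta R_s$. Counting cells covered exactly once in (2) gives
$$|Gz|\ge0.8\,t|z|\qquad(|z|\le2\rho). \tag{6}$$
Use the hypergraph with edges $\Gamma_s(j)$ and the interval $I=[0.8t,0.85t]$. By (2), Section A.1 applies with $\kappa=1/18$.

Let $\ell_s$ count the cells that are selected by a starred index or on which $\sigma$ disagrees with the parity predicted by $P^0$. Suppose for now that $\ell_s\le3\eta R_s$. By (2), $P^0$ has $O(\ell_s)$ stars.

**Covers.** A *cover* is a set of at most $\rho$ cells containing the support of $\sigma+Gz$, for some binary $z$ within distance $\rho$ of $P^0$. The cells counted by $\ell_s$ form a cover. So every cover minimizing $\partial$ has size $O(\ell_s)$. By (6), the vector $z$ of any cover $X$ is within distance $O(\ell_s+|X|)$ of $P^0$.

Let $K_1,K_2$ be small closed covers with vectors $z_1,z_2$. Let $Z$ be the set of indices where these vectors differ and whose edges lie in neither cover. We claim that $Z$ is empty.

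Otherwise, closedness says that its edges cover more than $0.8t|Z|$ cells outside $K_1$. They thus have fewer than $0.2t|Z|$ incidences in $K_1$, and likewise in $K_2$. The vector $G\mathbf 1_Z$ is supported in $K_1\cup K_2$, so each cell they cover outside this union is covered at least twice. They therefore cover fewer than $0.7t|Z|$ cells, contrary to (2).

Hence $z_1+z_2=y_1+y_2$, where the edges of $y_a$ lie in $K_a$. The vector $\sigma+G(z_1+y_1)=\sigma+G(z_2+y_2)$ shows that $K_1\cap K_2$ is a cover.

Take an inclusion-maximal cover $K$ among those minimizing $\partial$. It is closed. Its intersection with any small closed cover is a closed cover, which would have smaller $\partial$ if it were a proper subset of $K$. So $K$ lies in every small closed cover, and it is unique.

Let $P^1$ have stars at the edges inside $K$ and agree elsewhere with a vector $z$ for $K$. The claim with $K_1=K_2$ shows that this is well defined. The string $P^1$ is within distance $O(\ell_s)$ of $P^0$. It is unchanged if $P^0$ changes in $O(\eta R_s)$ coordinates and the load stays at most $3\eta R_s$, because the minimizing covers and their vectors stay the same.

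**One syndrome bit.** Let $K'$ be the cover obtained after flipping bit $k$ of $\sigma$. Minimality gives $\operatorname{cl}(K\cup\{k\})=\operatorname{cl}(K'\cup\{k\})$. Call this set $K^+$. It minimizes $\partial$ among covers containing $k$, a family common to both syndromes. By the claim, the two strings $P^1$ agree at every edge not inside $K^+$. They also agree at edges inside both $K$ and $K'$. Two applications of (5) bound their expected distance by $O(1)$.

**The output.** Draw independent uniform $\theta_j\in[1,2]$. Output $P^1(j)$ if $\ell_s\le\theta_j\eta R_s$, and output $P^0(j)$ otherwise. This defines the stage for every load.

Properties (a) and (b) hold stage by stage. For (b), replace each vector $z$ by $z+e_j$.

Changing one coordinate of $P^0$ or $\sigma$ changes $\ell_s$ by at most $t$. It crosses each threshold with probability at most $t/(\eta R_s)$, and only $O(\eta R_s)$ thresholds affect the output. So the expected change of the output is $O(1)$. The stages have independent randomness, which proves (c).

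In (d), the output of stage $r$ changes in $O(\tau_r)$ coordinates. The next load is then $O(\tau_r)=o(\eta R_{r-\delta})$. The next stage outputs the same string $P^1$ before and after the flip, so no later stage changes. ∎

### A.3 Typical configurations

Fix row $i$. A *configuration* specifies which bits of this row are recorded, including frozen bits, and the values of each partner's bits in the parts it uses. It is *good* if the following hold in every part.

- The graph of the part is sparse, and each partner has at most $2t/p$ ones.
- At most $100t/p'$ bits are recorded.
- Each partner has ones in at most $\log^2n$ recorded columns.

Let $\varphi_{\rm bad}$ be the component of $V_i\varphi$ on the remaining configurations. Call $\varphi$ *bounded* if its norm is at most one for each fixed assignment of all channel bits. Then
$$\|\varphi_{\rm bad}\|^2\le n^{-100}\qquad\text{for bounded }\varphi. \tag{7}$$
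This holds for any rule that assigns a string $P$ to each syndrome, since $V_i\varphi$ remains bounded.

To prove (7), note that some set of $x$ vertices violates sparsity with probability at most $(2n)^x(\sqrt\eta)^{tx/4}$. Chernoff's bound controls the partners' sizes. Now fix the $B$-rows. The operator $F_k$ takes the difference of two values, with $L^2$ factor $\sqrt{p(1-p)}$. Therefore any $h$ prescribed bits of a part are all recorded with squared norm at most $(4p)^h$. Among $u$ columns, at least $h$ are recorded with squared norm at most $(4pu)^h/h!$. A union bound gives the last two conditions.

An operator $X$ is *dominated* by a function $H$ of the configuration if $X^\dagger X\preceq H$. Dominating functions multiply across channels once the controls are fixed. We quote their values on good configurations.

### A.4 One channel

Fix a pair and a channel. Write $B_k=B_j[k]$, and let $X$ be any of the four operators $X_{xy}$.

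**Lemma 7.** The operators $\Theta_c$ and $X$ have norm $O(1)$. The following dominations hold up to $\lesssim$, uniformly in the controls of row $j$.

- (a) $X_{1y}$ is dominated by $\mathbf 1[\nu\ne1]+\eta$.
- (b) $\Theta_cX_{00}$ is dominated by $\mathbf 1[j\text{ is open or }h_j(D_\pi)=1]+\eta$.
- (c) $[X,A_e]/\sqrt p$ is dominated by $(p'/\eta)^2$ for $e\in\pi$. So is the change in $X$ when $\beta$ changes by $\lesssim p'$ and at most one further partner freezes its columns.
- (d) For $e\in\pi$, $[\Theta_c,A_e]X$ is dominated by $N^{-1}d_e(B_e+p')$. If the $d_k$ change by absolute amounts $\theta_k$, then $(\Delta\Theta_c)X$ is dominated by
$$\Big(\frac1N\sum_k\theta_k\Big)\sum_k\theta_k(F_k+p)(B_k+p').$$

*Proof.* **Insertions.** In one layer, define $M^a$ with real coefficients $a_k$ in place of $d_kd'_k$. Cauchy–Schwarz and $pp'=1/N$ give
$$(M^a)^\dagger M^a\preceq\Big(\frac1N\sum_k|a_k|\Big)\sum_k|a_k|\,\mathbf 1[k\text{ is the only witness in the layer}]. \tag{8}$$
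Thus $\|M\|\le1$. A change of $M$ has the form $M^a$. Also $[M,A_e]=(1-A_e)M^a$ with $a$ supported at $e$.

Consider a nonnegative combination of the operators $A_k+p$, $B_k+p'$ and $(A_k+p)(B_k+p')$. Conjugating it by a contraction that is diagonal in the bits does not increase it. By (3), a contraction diagonal in the records increases it by at most a constant factor. The operator $X$ is a sum of two products of three such contractions. Now (8) and (3) give (d).

**Removing the projectors.** Fix $B_j$ and the bits of row $i$ that $\nu$ does not count. Let $u$ be the number of counted columns with $B_k=1$. Then $T_c$ is zero or projects onto the all-zero assignment of those columns. In that state the number of recorded bits is binomial with parameters $u,p$. Replacing this number by its mean in $\nu$ gives an operator commuting with $T_c$. Hence
$$\|[\nu,T_c]\varphi\|^2\le4(p'/\eta)^2\,p\,\Big\langle\varphi,\sum_kB_k\varphi\Big\rangle.$$
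The symmetric estimate holds for $\nu'$. We have $X_{xy}-\nu_x\nu'_y=(2T_c-1)[\nu_x\nu'_y,T_c]$. By (3), this difference is dominated by a constant times
$$(p'/\eta)^2\Big(1+p\sum_kB_k\Big)+(p/\eta)^2\Big(1+p'\sum_kF_k\Big). \tag{9}$$
This is $O(\eta^2)$ on good configurations, which proves (a).

**Cancellation.** Expand $\varphi$ in the four Fourier characters of column $k$. This gives
$$\mathbb E_x\|\varphi(x^k)-\varphi(x)\|^2\le4\big\langle\varphi,(F_k/p+F'_k/p'+NF_kF'_k)\varphi\big\rangle.$$
Consequently, in each layer,
$$(T-M)^\dagger(T-M)\preceq2(\beta+\beta')^2+8\sum_{k:\,d_kd'_k>0}\big(p'F_k+pF'_k+F_kF'_k\big).$$
The right side commutes with $\nu\nu'$. On the support of $\nu\nu'$, everything except the sum of $F_kF'_k$ is $O(\eta)$.

Suppose $j$ is not open and fix the record of row $i$. If $\nu\ne0$, then $p'|D_\pi|\le2\eta$. By (3), the remaining sum is at most $3H+6\eta$, where $H$ counts the ones of $B_j$ in $D_\pi$ in this layer. So $\Theta_c\nu\nu'$ is dominated by a constant times $\mathbf 1[\nu\ne0]\prod_{\rm layers}(H+\eta)$.

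If some layer has $H=0$, this is $\lesssim\eta$. Otherwise it is $\lesssim\mathbf 1[\nu\ne0]$, and $\nu\ne0$ implies $h_j(D_\pi)=1$ by Lemma 5(a). Together with (9), this proves (b).

**Changing a cutoff.** The off-diagonal entry of $A_e$ in the record basis is at most $\sqrt p$. So $\|[\nu,A_e]\|\le\sqrt p\,p'/\eta$. Both $T_c$ and $\nu'$ commute with $A_e$, which gives the first part of (c).

For the second, let $H$ count recorded bits among the newly frozen columns. Then $|\Delta\nu|\lesssim(p'/\eta)(1+H)$. The portion of $H$ outside the ones of $B_j$ commutes with $T_c$. The binomial calculation bounds the remaining portion, applied after $T_c$, by $1+p\sum_kB_k$ in norm. Both quantities are $\lesssim1$ on good configurations. ∎

### A.5 One row

Fix row $i$, and temporarily treat its string $P$ and loads $\ell_s$ as free parameters. Group (4) by the level of this row as $V\sum_lw_lY_lV$, with $Y_{5/6+\delta}=0$. Summation by parts gives $U_{ij}=\sum_mU^{(m)}_{ij}$, where
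$$U^{(m)}_{ij}=V\lambda_m(Y_m-Y_{m+\delta})V.$$
In a channel of scale below $m$, the pattern sum is unrestricted in $x_c$, so $\nu$ cancels. Thus $U^{(m)}_{ij}$ commutes with queries to row $i$ in those channels. It also ignores loads at scales below $m$.

A *step of scale $r\ge m$* is one of the following operations $\Delta$.

1. Take the difference caused by changing $\ell_r$ by one.
2. Take the difference caused by replacing a bit of $P$ with a star. Here $r=m$.
3. Take the commutator with $A_e/\sqrt p$ for a channel bit $e$ of scale $r$.

Configurations refer to $V_i$ before the step. Count the opposite rows of high level by
$$\mathcal N_m(\varphi)=\sum_j\langle\varphi,(1-L'_{j,m^*-\delta})\varphi\rangle.$$

**Lemma 8.** For each step of scale $r\ge m$, on either side,
$$\frac{R_r}n\sum_j\|(\Delta U^{(m)}_{ij})\varphi\|^2\lesssim n^{6\delta}\Big(\frac{\|\varphi\|^2}N+\frac{\mathcal N_m(\varphi)}{nR_m}\Big)+n^2\|\varphi_{\rm bad}\|^2,$$
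$$\|(\Delta L_{i,m})\varphi\|\lesssim\|\varphi\|/\tau_r+n\|\varphi_{\rm bad}\|.$$

*Proof.* **Removing the phases.** If $u\ne j$ is open, the operator between the two factors $V$ commutes with $\varepsilon_{iu}$. Indeed, it is diagonal in $B_u$ and in all bits that $u$ freezes. We may therefore use the old $V$ on both sides of a starring step. The same holds for $L_{i,m}$.

Right multiplication by $\varepsilon_{ij}$ only changes the sign of $U^{(m)}_{ij}$, so we may apply all of $V_i$ to $\varphi$. The other factors of $V$ commute with functions of the configuration. We can thus drop $V$ and work with configurations. Bad ones contribute at most the stated error terms.

For a step of the third kind in a part not used by $j$, the operator is diagonal in $F_e$. Its normalized commutator is bounded by the difference between its values at $F_e=1$ and $F_e=0$.

On good configurations, a step changes $\lesssim1$ elements of the sets $D_\pi$. So $|\Delta\Lambda_m|$ and $|\Delta\lambda_m|$ are $\lesssim1/\tau_r$. This proves the second inequality. By Lemma 5(c), there are also numbers $\xi_u\ge0$, independent of $j$, with
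$$|\Delta f^j_u|\le\xi_u,\qquad\sum_u\xi_u\lesssim1. \tag{10}$$
In particular, each $\beta$ changes by $\lesssim p'$.

**Active and crowded partners.** Only configurations where some $\lambda_m$ is nonzero before or after the step contribute. Fix one, and fix a channel scale $s\ge m$. The parts omitted from $\lambda_m$ contribute at most $t/p'=o(\tau_s)$. Hence
$$o+\sum_{\pi\text{ of scale }s}\min(|D_\pi|,1/p')=O(\tau_s). \tag{11}$$

Call $j$ *active* if it is open or has $h_j(D_\pi)=1$ in at least $t/8$ parts of this scale. By Lemma 5(b), there are $O(\tau_s)$ active partners.

Suppose a term applies $\Theta_c$ at this scale. Each of its patterns has at least $t/2$ channels there with $(x_c,y_c)=(0,0)$. Discard one channel being differentiated. Discard also those where the step freezes more columns for $j$, of which there are at most 20 by (L2). For inactive $j$, at least $t/4$ of the rest contribute a factor $\lesssim\eta$ by Lemma 7(b). Such terms are $O(n^{-100})$ and can be ignored.

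Let $f_u$ be $f^j_u$ with no parts omitted. Call $\pi$ *heavy* if
$$p'\Big(|D_\pi|+\sum_{\text{partners }u}f_u\Big)\ge\eta/\log n.$$
If $\pi$ is not heavy, then $\nu=1$ for each of its partners, before and after the step. By (11), there are $\lesssim p'\tau_s/\eta=g\eta^2$ heavy parts.

Call $j$ *crowded* if it uses at least $t/8$ heavy parts. By (L3), at most $g$ partners are crowded. Suppose a pattern has $x_c=1$ in at least $t/4$ undifferentiated channels of this scale. Unless $j$ is crowded, Lemma 7(a) makes its contribution $O(n^{-100})$.

The product rule now leaves three kinds of terms. We change one channel at a time, so every other channel has matching versions of $\Theta_c$ and $X^c$. A changed channel has scale $s\ge r$, and therefore $R_r/n\le p$.

**A change in $\lambda_m$.** For an $A$-row, $Y_m-Y_{m+\delta}$ is a signed sum of $O(1)$ terms of the forms
$$w'_{m^*}T_{ij}Z_{m,m^*},\qquad w'_{l'}T_{ij}(Z_{m+\delta,l'}-Z_{m,l'}),\qquad w'_{l'}\Theta^{(l)}Z_{l,l'}\quad(l\in\{m,m+\delta\}).$$
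In the first, $w'_{m^*}$ commutes with the other factors and with the configuration. Omitting parts only lowers a load, so $0\preceq Vw'_{m^*}V\preceq1-L'_{j,m^*-\delta}$. These terms have total squared norm $O(\mathcal N_m(\varphi))$.

In the second, every pattern has more than $t/4$ channels of scale $m$ with $x_c=1$, so only crowded partners count. In the third, only the $O(\tau_{m+\delta})$ active partners count.

For a $B$-row, the terms instead have the forms
$$w_{m^*}(T_{ij}-\Theta^{(m^*)})Z_{m^*,m},\qquad w_l(T_{ij}-\Theta^{(l)})(Z_{l,m+\delta}-Z_{l,m}).$$
The first two estimates cover them. This is the only place where the sides differ.

Since $g\le R_m$ and $\tau_{m+\delta}\le R_m$, the contribution is
$$\lesssim\frac{R_r}{n\tau_r^2}\big(R_m\|\varphi\|^2+\mathcal N_m(\varphi)\big)\le n^{6\delta}\Big(\frac{\|\varphi\|^2}n+\frac{\mathcal N_m(\varphi)}{nR_m}\Big).$$

**A change in $X^c$.** We have $\Delta X^c_{1y}=-\Delta X^c_{0y}$. Patterns admissible for both values of $x_c$ therefore cancel. Each remaining pattern has exactly $t/4$ other channels of this scale with $x=1$. Only crowded partners count. Lemma 7(c) and (1) bound the contribution by
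$$\lesssim p\,g\,(p'/\eta)^2\|\varphi\|^2\le n^{2\delta}\|\varphi\|^2/N.$$

**A change in $\Theta_c$.** Only active partners count. If $u\ne j$ is active, then $f^j_u\ge1$ before and after the step. This is clear whenever $u$ is open. Otherwise, by (L2), at most 20 of its flagged parts are used by $j$ and at most 20 are altered.

So if $d_k>0$ for the pair $(i,j)$, the sum of $B_u[k]+p'$ over the other active partners of that part is below one. For every column $k$ this gives
$$\sum_{\substack{j\text{ active}\\ d_k>0\text{ before or after}}}(B_j[k]+p')\le3. \tag{12}$$

For partners using the queried part, Lemma 7(d) and (12) bound the contribution by $\lesssim p\cdot(pN)^{-1}\|\varphi\|^2=\|\varphi\|^2/N$.

In all other cases the controls change. By (10), $|\Delta d_k|\le\theta_k:=\sum_u\xi_u(B_u[k]+p')$, where $u$ ranges over the partners of the part containing $k$. Goodness gives $N^{-1}\sum_k\theta_k\lesssim p'$ in each part. It also gives $\sum_k\theta_k(F_k+p)\lesssim1$ when summed over all parts of this scale, since each partner uses only $t$ of them. Lemma 7(d) and (12) bound the contribution by $\lesssim pp'\|\varphi\|^2=\|\varphi\|^2/N$. ∎

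### A.6 Proof of Proposition 6

**Norm and initial state.** Equation (4) has $O(1)$ bounded terms, so $\|\widehat U_{ij}\|=O(1)$. The initial state is constant in the input. It has uniform locations, zero syndromes and empty records. Thus $V=1$, all $d_kd'_k=1$, and $w_{1/3}=w'_{1/3}=1$. The expectation of (9) in this state is $O(\eta^2)$, so $Z_{1/3,1/3}\psi_0=\psi_0+O(\eta)$. Finally, $\Theta^{(1/3)}$ annihilates constants. This proves the first assertion.

**Masked bits.** Consider a query to $c_{uv}$. If $u\ne i$ and $v\ne j$, it commutes with $U_{ij}$, which is diagonal in the other rows.

If $u=i$ and $v\ne j$, it multiplies by $\varepsilon_{iv}$ and flips $P(v)$, by Lemma 4(b). For an unstarred coordinate, the resulting change of $V$ cancels the phase. For a starred coordinate, the phase commutes with $U_{ij}$. The case $v=j$, $u\ne i$ is symmetric.

If $(u,v)=(i,j)$, the syndrome changes leave $U_{ij}$ fixed, and
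$$U_{ij}\varepsilon_{ij}=-U_{ij}=-\varepsilon_{ij}U_{ij}.$$
This is exactly the sign change in $O^{ij}$. The isometry $\mathcal J$ commutes with all masked-bit queries, so they contribute no error. The same argument shows that they commute with the row weights.

**Channel bits.** A channel bit of row $i$ commutes with every pair operator and row weight not involving that row. For the rest, apply Lemma 8 to $\mathcal J\varphi$. The factor $R_r/n=p$ cancels the normalization of the step.

**Cell bits.** Take a cell of row $i$ at scale $r$. Let $\zeta=(-1)^v$ be the operator flipping its syndrome bit. For an operator $U$ that ignores locations, put $U_\pm=(U\pm\zeta U\zeta)/2$. The isometry for this cell turns $U$ into $U_++JU_-$.

A cell bit is a projector $\Pi_b\otimes|u\rangle\langle u|$ on value and location. It commutes with $U_+$, and $\|J|u\rangle\|^2=R_r/n$. The commutator applied to $\varphi$ thus has norm at most
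$$\sqrt{R_r/n}\,\big(\|U_-\Pi_b\varphi'\|+\|U_-\varphi'\|\big),$$
where $\varphi'$ is obtained by applying the isometries of all other cells.

For $U=\mathbb EU^{(m)}_{ij}$ or $U=\mathbb EL_{i,m}$, the block of $U_-$ at a syndrome is half the difference caused by flipping that syndrome bit.

- If $r\le m$, express this difference as a sum of steps of scale $m$ or their reverses. A change from $0$ to $1$ in $P$ passes through a star.
- If $r>m$, both operators vanish unless one of the two syndromes has $\ell_s\le2\tau_s$ for all $s\ge m$. In that case Lemma 4(d) leaves only load steps at scales $r$ and $r-\delta$.

By Lemma 4(c), the expected number of steps is $O(1)$. Apply Lemma 8 and the triangle inequality within each syndrome block, then sum the squares over blocks. Steps at scale $r-\delta$ lose a factor $n^\delta$. There are always $O(n)$ steps, so (7) makes the total squared error from bad configurations $O(n^{-90})$ for bounded $\varphi$.

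Operations on the queried cell commute with the weights of opposite rows. Both vectors above therefore have $\mathcal N_m$ at most $\mathcal N_m(\mathcal J\varphi)$.

**Summing over query indices.** Write $\psi_a=\bigoplus_e\psi_{a,e}$ according to the queried bit. Each component is bounded, and there are $O(n^2)$ components. A channel or cell query changes the weights of only one row.

For $m^*>1/3$, the second inequality of Lemma 8 and the preceding paragraphs give
$$\|[\widehat L_{i,m^*-\delta},O]\psi_{a,e}\|\lesssim\frac{n^{4\delta}}{\sqrt{nR_{m^*}}}\|\psi_{a,e}\|+n^{-40}$$
for that row. These weights have expectation one initially. Summing over queries therefore gives, on either side,
$$\mathbb E\,\mathcal N_m(\mathcal J\psi_a)\lesssim\frac{n^{4\delta}q}{\sqrt{nR_{m^*}}},\qquad\text{so}\qquad\frac{\mathbb E\,\mathcal N_m(\mathcal J\psi_a)}{nR_m}\lesssim n^{4\delta-2/3-m/2}\le\frac{n^{4\delta}}N.$$
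For $m^*=1/3$, the trivial bound $\mathcal N_m\le n$ gives $\mathcal N_m/(nR_m)\le1/N$.

The first inequality of Lemma 8, summed over query indices, levels and both sides, now gives
$$\sum_{(i,j)\in E}\|(O^{ij}\widehat U_{ij}-\widehat U_{ij}O)\psi_a\|^2\lesssim n^{7\delta}\Big(\frac1N+\frac{n^{4\delta}}N\Big)\lesssim\frac{n^{11\delta}}N.\qquad∎$$
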